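\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title{Kolmogorov systems of maximal classification complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countably infinite amenable group and $0<h\le\infty$. To every probability preserving action of a countable amenable group we attach a $G$-action of completely positive entropy, with entropy $h$, from which the given action can be recovered. Hence $K$-automorphisms of a fixed entropy are exactly as hard to classify as arbitrary measure preserving transformations. The same construction reduces isomorphism to Kakutani equivalence.
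\end{abstract}

\maketitle

\section{Introduction}
In 1970, Ornstein \cite{O1} proved that entropy classifies Bernoulli shifts. The next class to consider is that of $K$-automorphisms, the transformations of completely positive entropy. Ornstein \cite{O2} found a $K$-automorphism which is not Bernoulli, and Ornstein and Shields \cite{OS} found uncountably many with the same entropy. For general ergodic transformations the isomorphism problem is now known to be very hard. They cannot be classified by countable structures (Hjorth \cite{Hj}), and their isomorphism relation is not Borel (Foreman, Rudolph and Weiss \cite{FRW}).

Classification problems are compared by Borel reducibility. Foreman has asked where isomorphism of $K$-automorphisms lies in this hierarchy (see \cite{Fo} and the introduction of \cite{GK}). We consider the problem in the following form:

Is it any easier to classify $K$-automorphisms than to classify all measure preserving transformations? What if the entropy is fixed, or if $\Z$ is replaced by another amenable group?

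Several lower bounds are known. Feldman \cite{Fe1} showed that $K$-automorphisms have no complete numerical Borel invariant. The closest result to ours is due to Gerber and Kunde \cite{GK}. They proved that the set of isomorphic pairs of $K$-automorphisms is complete analytic, even among diffeomorphisms, and that the same holds for Kakutani equivalence. This determines the complexity of these relations as sets of pairs, but not their position among equivalence relations. Hoffman \cite{Ho} reproduced many zero entropy counterexamples among $K$-automorphisms. For amenable groups with an element of infinite order, Dooley, Golodets, Rudolph and Sinel'shchikov \cite{DGRS} obtained uncountable families of actions of completely positive entropy by co-induction.

In this paper we show that the problem is no easier. Given a countably infinite amenable group $G$, a countable amenable group $\Lambda$ and $h\in(0,\infty]$, we construct one $G$-system $Y$ and one cocycle $c:G\times Y\to\Lambda$. For every ergodic $\Lambda$-system $\Omega$, the skew product $Y\times_c\Omega$ has completely positive entropy, has entropy $h$, and determines $\Omega$ up to isomorphism (Theorem \ref{main}). It follows that isomorphism of such $G$-actions is Borel bireducible with isomorphism of all probability preserving $G$-actions. When $G=\Z$, even the Kakutani class of $Y\times_c\Omega$ determines $\Omega$. So isomorphism of arbitrary transformations is also Borel reducible to Kakutani equivalence of $K$-automorphisms.

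We build $Y$ by the method of Dou \cite{D}, who carried the Toeplitz construction over to amenable groups. In that method a hierarchy of tilings takes the place of the periodic skeleton, and a word written on a large tile prescribes the content of the small tiles inside it. The tilings of \cite{D} have zero entropy, so they cannot be factors of our systems. We use independent random tilings instead. Each large tile receives a random label, and the word written on it is taken from a random code and depends on this label. We prove that every factor map preserves the labels at all sufficiently high levels. The cocycle is made from the labels, so it is preserved up to cohomology.

Several other ingredients have earlier sources. Combining recognizable blocks with random offsets is the mechanism of \cite{O2,OS}. Skew products over a Bernoulli base were used to produce $K$-automorphisms by Meilijson \cite{M}, Feldman \cite{Fe2} and Kalikow \cite{Ka}, and again in \cite{GK}. For random walks in random scenery, Austin \cite{A} recovered the entropy of the fibre from the skew product. Our treatment of the code is a form of list recovery from coding theory (see \cite{Gu}).

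Section 2 collects the facts we need on entropy and reducibility. In section 3 we set up the random tilings and the codes. The construction and the proofs of its properties occupy section 4.

\section{Preliminaries}
\subsection{Amenable groups and $G$-systems}
A countable group $G$, with identity $e_G$, is {\it amenable} if it has a {\it F{\o}lner sequence}, that is, nonempty finite sets $S_n$ with $|gS_n\triangle S_n|/|S_n|\to0$ for all $g\in G$. A {\it $G$-system} is a measure preserving Borel action of $G$ on a standard probability space. Factor maps and isomorphisms are understood modulo null sets. On a product $A^G$ we use the shift $(g'x)(g)=x(gg')$. With a product measure this is a {\it Bernoulli shift}. If $G$ is infinite, a nontrivial Bernoulli shift is mixing and (essentially) free.

Let $\Lambda$ be a countable group. A {\it cocycle} over a $G$-system $(Y,\mu)$ is a measurable map $c:G\times Y\to\Lambda$ with $c(gg',y)=c(g,g'y)c(g',y)$. For a $\Lambda$-system $(\Omega,\nu)$, the {\it skew product} $Y\times_c\Omega$ is $(Y\times\Omega,\mu\times\nu)$ with the action
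$$g(y,\omega)=(gy,c(g,y)\omega).$$

\subsection{Entropy}
Let $G$ be countably infinite and amenable, with a F{\o}lner sequence $(S_n)$. For a finite partition $P$ of a $G$-system $X$ and a finite set $S\subset G$, write $P^S=\bigvee_{g\in S}g^{-1}P$. Put $h(P)=\lim_n H(P^{S_n})/|S_n|$ and $h(X)=\sup_Ph(P)$. The system has {\it completely positive entropy} (is {\it CPE}) if $h(P)>0$ for every nontrivial $P$. Such a system is ergodic. For $G=\Z$ the nontrivial CPE systems are the $K$-automorphisms. See \cite{KL} for the basic theory.

The following is the Abramov--Rokhlin formula, proved for amenable groups by Ward and Zhang \cite{WZ}.

\begin{proposition}\label{AR}
With $P$ running over the finite partitions of $\Omega$,
$$h(Y\times_c\Omega)=h(Y)+\sup_P\lim_{n\to\infty}\frac1{|S_n|}\int H_\nu\Big(\bigvee_{g\in S_n}c(g,y)^{-1}P\Big)\,d\mu(y).$$
\end{proposition}

The next statement is a case of the product formula for Pinsker factors \cite{GTW}. We include its short proof.

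\begin{proposition}\label{pinsker}
Let $Z$ be a $G$-system and $B$ a Bernoulli shift. A finite partition $P$ of $B\times Z$ with $h(P)=0$ is measurable with respect to $Z$.
\end{proposition}
\begin{proof}
Suppose $a=H(P|Z)>0$. Choose a finite set $W\ni e_G$ and a finite partition $Q$, depending only on $Z$ and on the coordinates of $B$ in $W$, with $H(P|Q)+H(Q|P)<a/2$. There is $I\subset S_n$ with $|I|\ge|S_n|/|W|^2$ such that the sets $Wg$, $g\in I$, are disjoint. The partitions $g^{-1}Q$, $g\in I$, are then independent given $Z$, so
$$H(P^{S_n})\ge H(P^I|Z)\ge|I|\big(H(Q|Z)-H(Q|P)\big)\ge|I|a/2.$$
Hence $h(P)>0$.
\end{proof}

\subsection{Borel reducibility}
A {\it reduction} of an equivalence relation $\mathsf E$ to an equivalence relation $\mathsf F$ is a map $\Phi$ such that $x\mathsf Ex'$ if and only if $\Phi(x)\mathsf F\Phi(x')$. Two relations are {\it Borel bireducible} if there are Borel reductions in both directions. The actions of a countable group on a fixed atomless standard probability space form a Polish space in the weak topology. Two ergodic $\Z$-systems are {\it Kakutani equivalent} if they induce isomorphic transformations on some sets of positive measure.

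The following observation lets us restrict attention to ergodic actions. Let $\Sigma$ be the group of finitely supported permutations of $\N$. It is locally finite, hence amenable.

\begin{proposition}\label{nonergodic}
For a $\Gamma$-system $\Omega$, let $\Gamma\times\Sigma$ act on $\Omega^\N$, with $\Gamma$ acting diagonally and $\Sigma$ permuting the coordinates. Then $\Omega^\N$ is ergodic, and $\Omega^\N\cong(\Omega')^\N$ if and only if $\Omega\cong\Omega'$.
\end{proposition}
\begin{proof}
Ergodicity is the Hewitt--Savage law. The first coordinate of an isomorphism $\Omega^\N\to(\Omega')^\N$ is invariant under the permutations fixing $1$. By the same law it is a function $\theta(\omega_1)$. Thus the isomorphism is $\theta^\N$, where $\theta$ is a $\Gamma$-factor map. Its inverse has the same form, so $\theta$ is invertible. The converse is clear.
\end{proof}

\section{Random tilings of amenable groups}
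From now on $G$ is a countably infinite amenable group, $\Lambda$ is a countable amenable group, $0<h\le\infty$ and $\delta_n=2^{-n}$.

Let $S\ni e_G$ be a finite subset of $G$ and let $M<|S|$ and $R$ be positive integers. Declare each element of $G$, independently, to be a {\it center} with probability $p=M/|S|$. Give each center an independent uniform {\it rank} in $\{1,\ldots,R\}$. The {\it candidates} of $g\in G$ are the centers $z$ with $g\in Sz$. If one candidate has larger rank than all the others, we denote it by $d(g)$. Otherwise $d(g)$ is undefined. The {\it tile} of a center $z$ is $d^{-1}(z)\subset Sz$. The tiles are disjoint and depend equivariantly on the centers and ranks. Partitions of this kind are familiar for metric spaces \cite{CKR}.

\begin{lemma}\label{tiling}
Let $K\ni e_G$ be finite. Then $d$ is defined and constant on $K$ with probability at least
$$1-\exp(-M)-\frac{M^2}{2R}-M\sum_{g\in K}\frac{|gS\triangle S|}{|S|}.$$
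\end{lemma}
\begin{proof}
The element $e_G$ has no candidate with probability $(1-p)^{|S|}\le\exp(-M)$. It has two candidates of equal rank with probability at most $|S|^2p^2/(2R)$. Finally, $g$ and $e_G$ have the same candidates unless there is a center in $S^{-1}g\triangle S^{-1}$, a set with $|gS\triangle S|$ elements.
\end{proof}

Suppose that a $G$-system $(X,m)$ has the process of centers and ranks as a factor. Let $D\subset X$ be measurable and $\alpha>0$. Call $x\in D$ {\it $\alpha$-rare in $D$} if $e_G$ lies in a tile of $x$ and this tile has fewer than $\alpha|S|$ elements $g$ with $gx\in D$.

\begin{lemma}\label{rare}
The set of points which are $\alpha$-rare in $D$ has measure at most $M\alpha$.
\end{lemma}
\begin{proof}
Call this set $D_0$ and split it according to the value $d(e_G)=s^{-1}$, $s\in S$. By invariance,
$$m(D_0)=\int\big|\{s\in S: d(s)=e_G,\ sx\in D_0\}\big|\,dm(x).$$
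The integrand is at most $\alpha|S|$, and it vanishes unless $e_G$ is a center.
\end{proof}

We now choose a sequence of such tilings. First fix finite sets $e_\Lambda\in F_1\subset F_2\subset\cdots$ with union $\Lambda$ such that, writing $E_n=F_1F_2\cdots F_n$,
\begin{equation}\label{Fn}
|wF_n\triangle F_n|\le\delta_n|F_n|\quad\text{for all } n\ge2 \text{ and } w\in E_{n-1}.
\end{equation}
In particular $(F_n)$ is a F{\o}lner sequence of $\Lambda$. The tiling of {\it level $n$} will have parameters $S_n$, $M_n=n+2$ and $R_n=2^{n+1}M_n^2$. We write $p_n=M_n/|S_n|$, and $d_n$ for its center map.

To $S_n$ we attach a symmetric set $U_n\supset S_n$, a family $\cA_n$ of maps $S_n\to U_n$ containing the inclusion, and a number $b_n$. Maps other than the inclusion are needed only for Kakutani equivalence.
\begin{itemize}
\item If $G\ne\Z$, then $U_n=S_n\cup S_n^{-1}$, $\cA_n$ consists of the inclusion, and $b_n=0$.
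\item If $G=\Z$, we take $S_n=[-N_n,N_n]$ with $N_n$ dividing $N_{n+1}$. Then $U_n=[-nN_n,nN_n]$, $\cA_n$ consists of all nondecreasing maps, and $b_n=\gamma_n(1+\log(1+1/\gamma_n))$, where $\gamma_n=(n+1)/N_n$.
\end{itemize}

\begin{lemma}\label{count}
There is a family $\cA'_{n+1}$ of at most $\exp(b_n|S_{n+1}|)$ maps $S_{n+1}\to G$ with the following property. For every $\psi\in\cA_{n+1}$, some $\psi'\in\cA'_{n+1}$ satisfies $\psi(s)\in U_n\psi'(s)$ for all $s$.
\end{lemma}
\begin{proof}
Only $G=\Z$ needs an argument. Round the values of $\psi$ down to multiples of $N_n$. The result is a nondecreasing map from $S_{n+1}$ to a fixed ordered set with $k+1$ elements, where $k=2(n+1)N_{n+1}/N_n\le\gamma_n|S_{n+1}|$. The logarithm of the number of such maps is
$$\log\binom{|S_{n+1}|+k}{k}\le k\big(1+\log(1+|S_{n+1}|/k)\big)\le b_n|S_{n+1}|,$$
since the middle term increases with $k$.
\end{proof}

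Put $q_0=1$, $K_1=\{e_G\}$ and, for $n\ge1$,
\begin{gather*}
\alpha_n=\frac{\delta_n}{M_{n+1}|S_n|},\qquad \ell_n=n^{|E_n|}|U_n|,\qquad
q_n=\Big\lceil\frac{\ell_n|U_n|}{\alpha_n}\exp\Big(2+\frac{b_n}{\alpha_n}\Big)\Big\rceil,\\
V_n=U_1U_2\cdots U_n,\qquad J_n=V_n^{-1}V_nV_n,\qquad K_{n+1}=J_nU_n.
\end{gather*}

\begin{proposition}\label{param}
The sets $e_G\in S_1\subset S_2\subset\cdots$ can be chosen with union $G$, with $p_n<1$, and so that
\begin{enumerate}
\item $M_n\sum_{g\in K_n}|gS_n\triangle S_n|\le\delta_n|S_n|/2$ and $|E_n|\le\delta_n|S_n|$;
\item $H(p_n,1-p_n)+p_n\log(R_n|F_n|q_{n-1}q_n)\le\delta_n\min(h,1)/2$;
\item for $n\ge2$, $\alpha_{n-1}|S_n|\ge4nq_{n-1}$ and $|U_n||F_n|q_{n-1}q_n\le\exp(\alpha_{n-1}|S_n|/2)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose $S_1,\ldots,S_{n-1}$ are chosen. Then $K_n$, $\alpha_{n-1}$ and $q_{n-1}$ are fixed. We have $|U_n|\le2n|S_n|$, and $b_n\to0$ as $|S_n|\to\infty$. Hence $\log q_n=o(|S_n|)$. So every sufficiently large and sufficiently invariant $S_n$ satisfies the conditions. Since $G$ is infinite, such a set can be chosen to contain any given finite set.
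\end{proof}

Fix these sets. The $K_n$ increase to $G$, so $(S_n)$ is a F{\o}lner sequence. Let $\cG_n$ be the event that $d_n$ is defined and constant on $K_n$. By Lemma \ref{tiling},
\begin{equation}\label{good}
\cG_n\text{ has probability at least }1-\delta_n.
\end{equation}

We turn to the words which will be written on the tiles. Let $T_n=\Z/q_n\Z$. An {\it $n$-menu} is a family $(L_j)_{j\in U_{n+1}}$ of subsets of $T_n$, each with at most $\ell_n$ elements. A word $v\in T_n^{S_{n+1}}$ {\it fits} this menu if there are $u\in T_n$ and $\psi\in\cA_{n+1}$ with
$$\big|\{s\in S_{n+1}: v(s)+u\in L_{\psi(s)}\}\big|\ge\alpha_n|S_{n+1}|.$$

\begin{lemma}\label{fit}
A uniformly random word fits a given $n$-menu with probability at most $q_n\exp(-\alpha_n|S_{n+1}|)$.
\end{lemma}
\begin{proof}
Fix $u\in T_n$ and $\psi'\in\cA_{n+1}'$. Let $L_s^+$ be the union of the $L_j$ with $j\in U_n\psi'(s)\cap U_{n+1}$. The events $v(s)+u\in L_s^+$ are independent. Each has probability at most $\beta=\ell_n|U_n|/q_n$, and $\beta\le\alpha_n\exp(-2-b_n/\alpha_n)$. By the Chernoff bound, at least $\alpha_n|S_{n+1}|$ of them occur with probability at most
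$$(\mathrm e\beta/\alpha_n)^{\alpha_n|S_{n+1}|}\le\exp\big(-(\alpha_n+b_n)|S_{n+1}|\big).$$
Now sum over $u$ and $\psi'$ and use Lemma \ref{count}.
\end{proof}

A {\it code} is a sequence $f=(f_n)_{n\ge1}$ of maps
$$f_n:T_{n+1}\times F_{n+1}\times S_{n+1}\to T_n.$$
We choose all values of all $f_n$ independently and uniformly.

\begin{lemma}\label{short}
For almost every code $f$ there is $m_0$ with the following property. For $n\ge m_0$ and every $n$-menu, there are at most $|U_{n+1}|$ elements $t\in T_{n+1}$ such that $f_n(t,\lambda,\cdot)$ fits the menu for some $\lambda\in F_{n+1}$.
\end{lemma}
\begin{proof}
There are at most $2^{q_n|U_{n+1}|}$ menus, and words with different $t$ are independent. By Lemma \ref{fit} and Proposition \ref{param}(3), the assertion fails at $n$ with probability at most
$$\Big(2^{q_n}q_{n+1}|F_{n+1}|q_n\exp(-\alpha_n|S_{n+1}|)\Big)^{|U_{n+1}|}\le\exp(-n).$$
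The Borel--Cantelli lemma finishes the proof.
\end{proof}

\section{Construction}
This section proves the following theorem.

\begin{theorem}\label{main}
Let $G$ be a countably infinite amenable group, $\Lambda$ a countable amenable group and $0<h\le\infty$. There are a free $G$-system $Y$ and a cocycle $c:G\times Y\to\Lambda$ such that the systems $X_\Omega=Y\times_c\Omega$ have the following properties, for all ergodic $\Lambda$-systems $\Omega$ and $\Omega'$.
\begin{enumerate}
\item $X_\Omega$ is CPE and $h(X_\Omega)=h$.
\item $X_{\Omega'}$ is a factor of $X_\Omega$ if and only if $\Omega'$ is a factor of $\Omega$.
\item $X_\Omega\cong X_{\Omega'}$ if and only if $\Omega\cong\Omega'$.
\item For $G=\Z$, $X_\Omega$ and $X_{\Omega'}$ are Kakutani equivalent if and only if $\Omega\cong\Omega'$.
\end{enumerate}
\end{theorem}

\subsection{Construction of $Y$ and $c$}
Take independent tilings of all levels $n\ge1$. Besides its rank, give each center $z$ of level $n$ a {\it label} $\xi_n(z)\in F_n$ and an {\it offset} $u_n(z)\in T_{n-1}$, uniformly and independently. Let $\eta_n(g)$ be the triple of rank, label and offset if $g$ is a center of level $n$, and the symbol $*$ otherwise. By Proposition \ref{param}(2), $\sum_{n\ge1}H(\eta_n(e_G))<h$. Add one more independent i.i.d.\ field $\eta_0$, with values in a finite set or a Cantor set, so that
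\begin{equation}\label{sumh}
\sum_{n\ge0}H(\eta_n(e_G))=h.
\end{equation}

We also want {\it types} $\tau_n(g)\in T_n$, for $n\ge1$ and $g\in G$, which are prescribed by the next level:
\begin{equation}\label{rec}
\tau_n(g)=\begin{cases}
f_n\big(\tau_{n+1}(z),\xi_{n+1}(z),gz^{-1}\big)+u_{n+1}(z),&\text{if }d_{n+1}(g)=z,\\
0,&\text{if }d_{n+1}(g)\text{ is undefined.}
\end{cases}
\end{equation}
Let $Y$ be the compact zero-dimensional space of all configurations $y=(\eta,\tau)$, with the shift action. Write
$$\eta_{\le n}=(\eta_0,\ldots,\eta_n),\qquad y^{(n)}=\big((\tau_k)_{k\ge n},(\eta_k)_{k>n}\big).$$

To solve \eqref{rec}, take the random code $f$ independent of $\eta$. Set $\tau_n\equiv0$ for $n\ge N$ and define the lower types by \eqref{rec}. Let $\PP$ be a weak$^*$ limit point, as $N\to\infty$, of the resulting laws of $(f,y)$. It is invariant under the shift of $y$, it has the same $(f,\eta)$-marginal, and \eqref{rec} holds $\PP$-almost surely. Independence passes to weak$^*$ limits, so for every $n$,
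\begin{equation}\label{indep}
\big(\eta_{\le n},(f_k)_{k<n}\big)\text{ is independent of }\big(y^{(n)},(f_k)_{k\ge n}\big)\text{ under }\PP.
\end{equation}

Let $\mu_f$ be the conditional law of $y$ given $f$. For almost every $f$ it is $G$-invariant, gives $\eta$ the law described above, satisfies \eqref{rec}, and makes $\eta_{\le n}$ independent of $y^{(n)}$ for all $n$. We fix such an $f$ which also satisfies Lemma \ref{short} and Lemma \ref{foreign} below. Neither lemma involves $\Omega$. Our system is $(Y,\mu)$ with $\mu=\mu_f$. It is free because it has a nontrivial Bernoulli factor. Since $\eta_{\le n}$ and $y^{(n)}$ determine $y$, the system $Y$ is the direct product of the Bernoulli shift $\eta_{\le n}$ and the factor $y^{(n)}$.

Iterating \eqref{rec} gives the following locality property.
\begin{enumerate}
\item[(L)] For $k\le n$, the type $\tau_k(g)$ is determined by $\eta_{\le n}$, by $f_1,\ldots,f_{n-1}$ and by the restriction of $\tau_n$ to $V_n^{-1}g$.
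\end{enumerate}

Next we define the cocycle. Let $\lambda_n(y)=\xi_n(d_n(e_G))$ be the label of the level $n$ tile containing $e_G$, with $\lambda_n(y)=e_\Lambda$ if there is no such tile. Put $w_0=e_\Lambda$ and
$$w_n(y)=\lambda_1(y)\lambda_2(y)\cdots\lambda_n(y)\in E_n.$$
By \eqref{good}, almost every $y$ lies in $\cG_n$ for all large $n$. So for each $g$ we have $\lambda_n(gy)=\lambda_n(y)$ for all large $n$, and the sequence in
$$c(g,y)=\lim_{n\to\infty}w_n(gy)w_n(y)^{-1}$$
is eventually constant. This defines a cocycle. The cohomologous cocycle
$$c_n(g,y)=w_n(gy)^{-1}c(g,y)w_n(y)$$
depends only on $(\eta_k)_{k>n}$, and $c_0=c$.

Call $y$ {\it $n$-deep} if $d_k$ is defined and constant on $J_n$ for every $k>n$. In that case
\begin{equation}\label{deepc}
c(g,y)=w_n(gy)w_n(y)^{-1}\quad\text{for }g\in J_n.
\end{equation}
Since $K_{n+1}=J_nU_n$, we also have the following.
\begin{enumerate}
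\item[(D)] If $y\in\cG_k$ for all $k>n$, then for each $j\in U_n$ the point $jy$ is $n$-deep and $\lambda_{n+1}(jy)=\lambda_{n+1}(y)$.
\end{enumerate}
In particular $y$ is $k$-deep with probability at least $1-\delta_k$. For such $y$ and $n<k$, \eqref{deepc} shows that $c_n(\cdot,y)$ takes at most $|F_{n+1}\cdots F_k|\le|E_k|$ values on $S_k$. By Proposition \ref{param}(1),
\begin{equation}\label{range}
\int|c_n(S_k,y)|\,d\mu(y)\le2\delta_k|S_k|\qquad(k>n\ge0).
\end{equation}

\subsection{Entropy of $X_\Omega$}
Let $\zeta_k$ be $(\eta_k(e_G),\tau_k(e_G))$ if $e_G$ is a center of level $k$, and $*$ otherwise. By \eqref{rec}, the translates of the $\zeta_k$ with $k>n$ generate the factor $y^{(n)}$. By Proposition \ref{param}(2), this factor has entropy at most $\sum_{k>n}H(\zeta_k)\le\delta_n$. The product decomposition of $Y$ and \eqref{sumh} now give $h(Y)=h$.

For a finite partition $P$ of $\Omega$, the integral in Proposition \ref{AR} is at most $2\delta_n|S_n|\log|P|$ by \eqref{range}. Hence $h(X_\Omega)=h$.

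\subsection{Complete positivity of the entropy}
The offsets hide the high levels from any bounded window, in the following sense.

\begin{lemma}\label{tail}
Let $\phi$ be a continuous function from $Y$ to a finite set. For all large $n$, the conditional law of $(\phi,w_n)$ given $y^{(n)}$ is almost surely within $8\delta_n$, in total variation, of the product of the law of $\phi$ and the uniform law on $F_n$.
\end{lemma}
\begin{proof}
For large $n$, $\phi$ depends only on coordinates of level at most $n-2$ at sites of $V_{n-2}$. By (L) it is determined by $\eta_{\le n-2}$ and by $\tau_{n-2}$ on $K_{n-1}$. So on $\cG_{n-1}$ we can write
$$\phi=\phi_n\big(\eta_{\le n-1},\tau_{n-1}(z)\big),\qquad z=d_{n-1}(e_G)\in K_n.$$
Extend $\phi_n$ arbitrarily off $\cG_{n-1}$. On $\cG_{n-1}\cap\cG_n$, the sites $z$ and $e_G$ have the same center $z^*$ of level $n$.

Condition on $y^{(n)}$, on $\eta_{\le n-1}$ and on the centers and ranks of level $n$, and suppose that $\cG_{n-1}\cap\cG_n$ holds. The pair $(u_n(z^*),\xi_n(z^*))$ is still uniform on $T_{n-1}\times F_n$. By \eqref{rec}, so is $(\tau_{n-1}(z),\lambda_n)$. By \eqref{Fn}, the law of $w_n=w_{n-1}\lambda_n$ is within $\delta_n$ of the uniform law on $F_n$.

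The event $\cG_{n-1}\cap\cG_n$ is independent of $y^{(n)}$ and has probability at least $1-3\delta_n$. Therefore the law of $(\phi,w_n)$ given $y^{(n)}$ is within $4\delta_n$ of the law of $(\phi_n(\eta_{\le n-1},t),w)$, where $(t,w)$ is uniform on $T_{n-1}\times F_n$ and independent of $\eta_{\le n-1}$. This last law is a product and does not depend on $y^{(n)}$. Averaging over $y^{(n)}$ shows that its first marginal is within $4\delta_n$ of the law of $\phi$.
\end{proof}

Let $\Omega$ be ergodic and put $\omega_n=w_n(y)^{-1}\omega$. Then $\omega_n$ has law $\nu$, is independent of $y$, and is transformed by the cocycle $c_n$. So $X_\Omega$ is the direct product of the Bernoulli shift $\eta_{\le n}$ and the factor $(y^{(n)},\omega_n)$.

Let $A$ be an atom of a finite partition of $X_\Omega$ with zero entropy. By Proposition \ref{pinsker}, $1_A=a_n(y^{(n)},\omega_n)$ for every $n$. Take a continuous real function $\phi$ on $Y$ with finitely many values and a bounded measurable function $\chi$ on $\Omega$. Lemma \ref{tail} gives
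\begin{align*}
\int 1_A\,\phi(y)\chi(\omega)&=\int a_n(y^{(n)},\omega_n)\,\phi(y)\,\chi(w_n\omega_n)\\
&=\int\phi\,d\mu\cdot\int a_n(y^{(n)},\omega_n)\frac1{|F_n|}\sum_{w\in F_n}\chi(w\omega_n)+o(1).
\end{align*}
By the mean ergodic theorem the right side tends to $\int\phi\,d\mu\cdot(\mu\times\nu)(A)\int\chi\,d\nu$. The products $\phi(y)\chi(\omega)$ span a dense subspace of $L^2$, so $1_A$ is constant. Thus $X_\Omega$ is CPE, and Theorem \ref{main}(1) is proved.

\subsection{Ergodicity of the cocycle}
The first half of the next proof is the usual argument that mixing is incompatible with recurrence (compare \cite{SW}).

\begin{proposition}\label{ergodic}
Let $\Lambda$ act by Borel automorphisms on a standard Borel space $Z$. If $\Theta:Y\to Z$ is measurable and $\Theta(gy)=c(g,y)\Theta(y)$, then $\Theta$ is almost everywhere equal to one point of $Z$, and this point is fixed by $\Lambda$.
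\end{proposition}
\begin{proof}
The map $\Theta_n=w_n^{-1}\Theta$ satisfies $\Theta_n(gy)=c_n(g,y)\Theta_n(y)$. We claim that it depends only on $y^{(n)}$. Let $B$ be the Bernoulli shift $\eta_{\le n}$ and let $\chi$ be a bounded Borel function on $Z$. Let $v(y^{(n)})\in L^2(B)$ be the function $\chi(\Theta_n(\cdot,y^{(n)}))$ minus its mean. We must show that $v=0$. Note that $v(gy^{(n)})=gv(y^{(n)})$ whenever $c_n(g,y)=e_\Lambda$.

If $v\neq0$, there is a nonzero $v_0$ of mean zero such that $A=\{y:\|v(y^{(n)})-v_0\|<\|v_0\|/4\}$ has positive measure. If $y\in A$, $gy\in A$ and $c_n(g,y)=e_\Lambda$, then $\|gv_0-v_0\|<\|v_0\|/2$. As $B$ is mixing, this inequality holds for only finitely many $g$, say $N$ of them. By the cocycle identity, $c_n(\cdot,y)$ is then at most $N$-to-one on $\{g:gy\in A\}$. So \eqref{range} yields $\mu(A)|S_k|\le2N\delta_k|S_k|$ for all $k>n$. This contradiction proves the claim.

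Hence $\Theta=w_n\Theta_n$ is a function of $(y^{(n)},w_n)$ for every $n$. By Lemma \ref{tail} it is independent of every continuous finite-valued function on $Y$. So it is a constant $z_0$.

Now $w_n^{-1}z_0=\Theta_n(y^{(n)})$. By Lemma \ref{tail} again, for large $n$ the map $w\mapsto w^{-1}z_0$ is constant on a subset of $F_n$ with at least $(1-8\delta_n)|F_n|$ elements. Given $\lambda\in\Lambda$, for large $n$ this subset contains a pair $w,\lambda w$. Therefore $\lambda z_0=z_0$.
\end{proof}

\subsection{Rigidity of the labels}
Starting from a guess for the types of level $m$, we form short lists of guesses at all higher levels. Let $\phi$ be a $T_m$-valued function on any $G$-space. Put
$$L_m^\phi(x)=\{\phi(jx):j\in U_m\}.$$
For $n\ge m$, let $L^\phi_{n+1}(x)$ be the set of $t\in T_{n+1}$ such that $f_n(t,\lambda,\cdot)$ fits the menu $(L_n^\phi(jx))_{j\in U_{n+1}}$ for some $\lambda$. If this set has more than $|U_{n+1}|$ elements, replace it by the empty set. By Lemma \ref{short}, no replacement occurs when $m\ge m_0$. We always have $|L_n^\phi(x)|\le|U_n|$. Moreover, $L_n^\phi(x)$ is determined by $f_1,\ldots,f_{n-1}$ and the values $\phi(gx)$, $g\in V_n$.

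A {\it test} is a continuous map $\phi_0:Y\times\{1,\ldots,r\}\to T_m$, for some $r$ and $m$. There are countably many tests. Given a test, $n\ge\max(m,r)$ and a map $\kappa:E_n\to\{1,\ldots,r\}$, put $\phi_\kappa(y)=\phi_0(y,\kappa(w_n(y)))$. For $\lambda\in F_{n+1}$ define
$$L_{n,\lambda}(y)=\begin{cases}\bigcup_\kappa L_n^{\phi_\kappa}(y),&\text{if $y$ is $n$-deep and }\lambda_{n+1}(y)\ne\lambda,\\ \emptyset,&\text{otherwise.}\end{cases}$$
This set has at most $\ell_n$ elements. The union over $\kappa$ is what allows one code to serve all $\Omega$. Let $\cB_n$ be the set of $y$ such that, for some $t$ and $\lambda$, the word $f_n(t,\lambda,\cdot)$ fits the menu $(L_{n,\lambda}(jy))_{j\in U_{n+1}}$. It depends on $f$ and on the test.

\begin{lemma}\label{foreign}
For almost every code $f$ the following holds. For every test and $\mu_f$-almost every $y$, only finitely many $n$ satisfy $U_{n+1}y\cap\cB_n\ne\emptyset$.
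\end{lemma}
\begin{proof}
We fix a test and work with $\PP$. Let $n\ge\max(m,r)$ be so large that $\phi_0$ depends only on coordinates of level at most $n$ at sites of $V_n$. By (L), each $L_n^{\phi_\kappa}(jy)$ is determined by $\eta$, by $f_1,\ldots,f_{n-1}$ and by $\tau_n$ on $J_nj$.

Fix $t$ and $\lambda$. If $jy$ is $n$-deep and $\lambda_{n+1}(jy)\ne\lambda$, then $J_nj$ lies in one tile of level $n+1$, and the label of this tile is not $\lambda$. By \eqref{rec}, the whole menu $(L_{n,\lambda}(jy))_j$ is therefore a function of
$$\eta,\qquad\tau_{n+1},\qquad f_1,\ldots,f_{n-1},\qquad\big(f_n(\cdot,\lambda',\cdot)\big)_{\lambda'\ne\lambda}.$$
By \eqref{indep} with $n+1$ in place of $n$, the word $f_n(t,\lambda,\cdot)$ is independent of these variables. Lemma \ref{fit} and Proposition \ref{param}(3) give
$$|U_{n+1}|\,\PP(y\in\cB_n)\le|U_{n+1}|q_{n+1}|F_{n+1}|q_n\exp(-\alpha_n|S_{n+1}|)\le\exp(-n).$$
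The lemma follows from the invariance of $\PP$, the Borel--Cantelli lemma and the countability of the set of tests.
\end{proof}

Let $\Omega$ be ergodic and $X=X_\Omega$. We regard functions and subsets of $Y$ as functions and subsets of $X$. We compare $X$ with an ergodic $G$-system $X'$ in one of two situations.
\begin{enumerate}
\item[(a)] $X'=X$. We put $A=A'=X$ and let $\rho$ be the identity.
\item[(b)] $G=\Z$, and $\rho:A'\to A$ is an isomorphism of the transformations induced on sets $A'\subset X'$ and $A\subset X$ of positive measure. We extend $\rho$ to $X'$ by applying it to the last point of the orbit, at or before time $0$, which lies in $A'$.
\end{enumerate}
In both situations preimages under $\rho$ of null sets are null. Since $X$ is free, there is a unique cocycle $\sigma:G\times X'\to G$ with $\rho(gx')=\sigma(g,x')\rho(x')$. For almost every $x'$ and all large $n$,
\begin{equation}\label{tame}
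\sigma(z,x')\in U_n\quad\text{and}\quad\sigma(\cdot,zx')|_{S_n}\in\cA_n\qquad\text{for all }z\in S_n^{-1}.
\end{equation}
In (a) this is trivial, as $\sigma(g,x')=g$. In (b) the function $\sigma(1,\cdot)$ is nonnegative, and it is integrable by Kac's formula. So $\sigma(k,x')$ is nondecreasing in $k$, and $|\sigma(k,x')|\le C(x')|k|$ by the ergodic theorem. This gives \eqref{tame} for $n\ge3C(x')$.

\begin{theorem}\label{rigid}
In either situation, let $\pi:X'\to Y$ be a factor map. Then for almost every $x'$ we have $\lambda_n(\pi x')=\lambda_n(\rho x')$ for all large $n$.
\end{theorem}
\begin{proof}
We mark the data of $\pi x'$ with a prime. Fix $m\ge m_0$. Since $\rho:A'\to A$ is invertible, we can choose a test $\phi_0$ and a measurable map $P:\Omega\to\{1,\ldots,r\}$ such that $\phi(y,\omega)=\phi_0(y,P(\omega))$ satisfies
\begin{equation}\label{guess}
\phi(\rho x')=\tau'_m(d'_m(e_G))
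\end{equation}
for all $x'\in A'$ at which the right side is defined, except on a set of measure at most $\delta_m$. Write $L_n=L_n^\phi$.

If $y$ is $n$-deep, then \eqref{deepc} gives $\phi(g(y,\omega))=\phi_\kappa(gy)$ for $g\in V_n$, where $\kappa(w)=P(w\,w_n(y)^{-1}\omega)$. Hence, for $n\ge\max(m,r)$,
\begin{equation}\label{incl}
L_n(y,\omega)\subset L_{n,\lambda}(y)\quad\text{if $y$ is $n$-deep and }\lambda_{n+1}(y)\ne\lambda.
\end{equation}
For $n\ge m$ define
\begin{align*}
D_n&=\{x':\tau_n'(e_G)\in L_n(\rho x')\},\\
D_n^*&=\{x'\in D_n:\rho x'\text{ is $n$-deep and }\lambda_{n+1}(\rho x')\ne\lambda_{n+1}(\pi x')\}.
\end{align*}
Let $A'_m$ be the set of $x'\in A'$ which satisfy \eqref{guess} and, for every $n\ge m$, the following conditions:
\begin{enumerate}
\item[(i)] $\pi x'\in\cG_n$, and \eqref{tame} holds;
\item[(ii)] no point $gx'$ with $g\in S_n^{-1}$ is $\alpha_n$-rare in $D_n$ or in $D_n^*$, with respect to the primed tiling of level $n+1$.
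\end{enumerate}
By Lemma \ref{rare}, (ii) fails at $n$ with probability at most $2|S_n|M_{n+1}\alpha_n=2\delta_n$. So the measure of $A'\setminus A'_m$ tends to $0$ as $m\to\infty$.

Take $x'\in A_m'$ and put $z_n=d'_n(e_G)$. Then $z_n\in S_n^{-1}\subset K_{n+1}$, so $z_n$ lies in the tile of $z_{n+1}$.

{\bf Step 1.} We show that $z_nx'\in D_n$ for all $n\ge m$. By \eqref{tame}, $\rho x'\in U_m\rho(z_mx')$. So the case $n=m$ follows from \eqref{guess}.

Suppose $z_nx'\in D_n$. Let $t$, $\lambda$ and $u$ be the primed type, label and offset of level $n+1$ at $z=z_{n+1}$. Put $x=\rho(zx')$ and $\psi=\sigma(\cdot,zx')|_{S_{n+1}}\in\cA_{n+1}$. For every site $sz$ in the tile of $z$,
\begin{equation}\label{site}
\tau_n'(sz)=f_n(t,\lambda,s)+u,\qquad\lambda_{n+1}(\pi(szx'))=\lambda,\qquad\rho(szx')=\psi(s)x.
\end{equation}
By (ii), at least $\alpha_n|S_{n+1}|$ of these sites have $szx'\in D_n$. For each of them, $f_n(t,\lambda,s)+u\in L_n(\psi(s)x)$. So $f_n(t,\lambda,\cdot)$ fits the menu $(L_n(jx))_j$. As $m\ge m_0$, this gives $t\in L_{n+1}(x)$, that is, $zx'\in D_{n+1}$.

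{\bf Step 2.} We show that, for almost every $x'\in A_m'$, $z_nx'\notin D_n^*$ for all large $n$. Suppose $n\ge\max(m,r)$ and $z_nx'\in D_n^*$, and keep the notation of step 1. By (ii), at least $\alpha_n|S_{n+1}|$ sites $sz$ of the tile have $szx'\in D_n^*$. By \eqref{site} and \eqref{incl}, each of them satisfies $f_n(t,\lambda,s)+u\in L_{n,\lambda}(\psi(s)x)$. Hence $x\in\cB_n$. But $x\in U_{n+1}\rho x'$ by \eqref{tame}. By Lemma \ref{foreign}, this happens for only finitely many $n$.

{\bf Step 3.} By \eqref{tame}, $\rho(z_nx')\in U_n\rho x'$. So by (D), for almost every $x'\in A'_m$ and all large $n$, the point $\rho(z_nx')$ is $n$-deep and has the same $\lambda_{n+1}$ as $\rho x'$. Since $z_nx'\in D_n\setminus D_n^*$, we conclude that
$$\lambda_{n+1}(\rho x')=\lambda_{n+1}(\rho(z_nx'))=\lambda_{n+1}(\pi(z_nx'))=\lambda_{n+1}(\pi x').$$

Letting $m\to\infty$ proves the assertion almost everywhere on $A'$. Moving $x'$ along its orbit changes only finitely many terms of either sequence of labels. So the assertion holds almost everywhere on $X'$.
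\end{proof}

\subsection{Recovery of $\Omega$ from $X_\Omega$}
\begin{proposition}\label{recover}
In either situation, suppose that $x'\mapsto(\pi x',\omega'(x'))$ is a factor map from $X'$ to $X_{\Omega'}$, where $(\Omega',\nu')$ is ergodic. Then there is a factor map $\theta:\Omega\to\Omega'$ such that
\begin{equation}\label{orbit}
\omega'(x')\in\Lambda\,\theta(\omega)\quad\text{for almost every }x'\in A',\text{ where }\rho x'=(y,\omega).
\end{equation}
\end{proposition}
\begin{proof}
By Theorem \ref{rigid}, the sequence $w_n(\pi x')w_n(\rho x')^{-1}$ is eventually equal to some $b(x')\in\Lambda$. From the definition of $c$,
$$c(g,\pi x')=b(gx')\,c\big(\sigma(g,x'),\rho x'\big)\,b(x')^{-1}.$$
So $\Theta'(x')=b(x')^{-1}\omega'(x')$ satisfies
\begin{equation}\label{theta}
\Theta'(gx')=c\big(\sigma(g,x'),\rho x'\big)\Theta'(x').
\end{equation}
Define $\Theta:X\to\Omega'$ by
$$\Theta(j\rho x')=c(j,\rho x')\Theta'(x')\qquad(j\in G,\ x'\in A').$$
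The translates of $A$ cover $X$ by ergodicity. If $j_1\rho x_1'=j_2\rho x_2'$, then $x_2'=gx_1'$ for some $g$, and $j_1=j_2\sigma(g,x_1')$ by freeness. So $\Theta$ is well defined by \eqref{theta}. It satisfies
$$\Theta(gy,c(g,y)\omega)=c(g,y)\Theta(y,\omega).$$

Let $Z$ be the standard Borel space of measurable maps $\Omega\to\Omega'$ modulo $\nu$-null sets, with the action $\lambda\cdot\theta=\lambda\circ\theta\circ\lambda^{-1}$. Proposition \ref{ergodic} applies to $y\mapsto\Theta(y,\cdot)$. Hence $\Theta(y,\omega)=\theta(\omega)$ for a $\Lambda$-equivariant map $\theta$, and \eqref{orbit} holds.

It remains to check that $\theta_*\nu=\nu'$. Let $N\subset\Omega'$ be a null Borel set. Then $\omega'(x')\notin\Lambda N$ almost everywhere. By \eqref{orbit}, the invariant set $\theta^{-1}(\Lambda N)$ is not conull, so it is null. Thus $\theta_*\nu$ is invariant and absolutely continuous with respect to the ergodic measure $\nu'$. Hence the two measures coincide.
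\end{proof}

We can now finish the proof of Theorem \ref{main}. A factor map or isomorphism $\theta:\Omega\to\Omega'$ gives the factor map or isomorphism ${\rm id}\times\theta:X_\Omega\to X_{\Omega'}$. This proves the ``if'' parts of (2)--(4). The ``only if'' part of (2) is Proposition \ref{recover} in situation (a).

Suppose that $X_\Omega$ and $X_{\Omega'}$ are isomorphic, or that $G=\Z$ and they are Kakutani equivalent. Apply Proposition \ref{recover} to the equivalence and to its inverse, in situation (a) or (b) respectively. We obtain factor maps $\theta:\Omega\to\Omega'$ and $\theta':\Omega'\to\Omega$. By \eqref{orbit}, $\theta'\theta(\omega)\in\Lambda\omega$ on a set of positive measure, hence almost everywhere by ergodicity.

Partition $\Omega$ into sets $\Omega_\lambda$ on which $\theta'\theta(\omega)=\lambda\omega$. The measures of the sets $\lambda\Omega_\lambda$ add up to $1$. Their union is conull because $\theta'\theta$ preserves $\nu$. So they are disjoint modulo null sets, and $\theta'\theta$ is injective on a conull set. Therefore $\theta$ is an isomorphism. This proves (3) and (4). \qed

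\begin{corollary}\label{cor}
Let $G$ be a countably infinite amenable group and $0<h\le\infty$.
\begin{enumerate}
\item For every countable amenable group $\Gamma$, isomorphism of all probability preserving $\Gamma$-actions is continuously reducible to isomorphism of free CPE $G$-actions of entropy $h$. In particular, the latter relation is Borel bireducible with isomorphism of all probability preserving $G$-actions.
\item Isomorphism of all measure preserving transformations is continuously reducible to Kakutani equivalence of $K$-automorphisms of entropy $h$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} with $\Lambda=\Gamma\times\Sigma$, and send a $\Gamma$-action $\Omega$ to $X_{\Omega^\N}$. By Proposition \ref{nonergodic} this map is a reduction. Its values act on one fixed atomless probability space. It is weakly continuous, because $\Omega\mapsto\Omega^\N$ is weakly continuous and each $c(g,\cdot)$ takes countably many values. Taking $\Gamma=G$ gives the bireducibility, and taking $\Gamma=G=\Z$ gives (2).
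\end{proof}

Thus every lower bound for the general isomorphism problem passes to $K$-automorphisms of entropy $h$, both for isomorphism and for Kakutani equivalence. For example, neither relation is classifiable by countable structures, by \cite{Hj}. Isomorphism of countable graphs reduces to both, by \cite[Theorem 56]{Fo}.

The result of \cite{GK} holds for diffeomorphisms, while our construction is purely measurable. This leaves the following question.
\begin{question}
Is isomorphism of all measure preserving transformations Borel reducible to isomorphism of volume preserving $C^\infty$ $K$-diffeomorphisms of some compact manifold?
\end{question}

\begin{thebibliography}{99}
\bibitem{A} T. Austin, {\it Scenery entropy as an invariant of RWRS processes}, arXiv:1405.1468.
\bibitem{CKR} G. Calinescu, H. Karloff and Y. Rabani, {\it Approximation algorithms for the 0-extension problem}, SIAM J. Comput. {\bf 34} (2005), 358--372.
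\bibitem{DGRS} A. H. Dooley, V. Ya. Golodets, D. J. Rudolph and S. D. Sinel'shchikov, {\it Non-Bernoulli systems with completely positive entropy}, Ergodic Theory Dynam. Systems {\bf 28} (2008), 87--124.
\bibitem{D} D. Dou, {\it Minimal subshifts of arbitrary mean topological dimension}, Discrete Contin. Dyn. Syst. {\bf 37} (2017), 1411--1424.
\bibitem{Fe1} J. Feldman, {\it Borel structures and invariants for measurable transformations}, Proc. Amer. Math. Soc. {\bf 46} (1974), 383--394.
\bibitem{Fe2} J. Feldman, {\it New $K$-automorphisms and a problem of Kakutani}, Israel J. Math. {\bf 24} (1976), 16--38.
\bibitem{Fo} M. Foreman, {\it The complexity of the structure and classification of dynamical systems}, arXiv:2203.10655.
\bibitem{FRW} M. Foreman, D. J. Rudolph and B. Weiss, {\it The conjugacy problem in ergodic theory}, Ann. of Math. {\bf 173} (2011), 1529--1586.
\bibitem{GK} M. Gerber and P. Kunde, {\it Non-classifiability of Kolmogorov diffeomorphisms up to isomorphism}, arXiv:2307.13823.
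\bibitem{GTW} E. Glasner, J.-P. Thouvenot and B. Weiss, {\it Entropy theory without a past}, Ergodic Theory Dynam. Systems {\bf 20} (2000), 1355--1370.
\bibitem{Gu} V. Guruswami, {\it List Decoding of Error-Correcting Codes}, Lecture Notes in Comput. Sci. 3282, Springer, 2004.
\bibitem{Hj} G. Hjorth, {\it On invariants for measure preserving transformations}, Fund. Math. {\bf 169} (2001), 51--84.
\bibitem{Ho} C. Hoffman, {\it A $K$ counterexample machine}, Trans. Amer. Math. Soc. {\bf 351} (1999), 4263--4280.
\bibitem{Ka} S. Kalikow, {\it $T,T^{-1}$ transformation is not loosely Bernoulli}, Ann. of Math. {\bf 115} (1982), 393--409.
\bibitem{KL} D. Kerr and H. Li, {\it Ergodic Theory: Independence and Dichotomies}, Springer, 2016.
\bibitem{M} I. Meilijson, {\it Mixing properties of a class of skew-products}, Israel J. Math. {\bf 19} (1974), 266--270.
\bibitem{O1} D. S. Ornstein, {\it Bernoulli shifts with the same entropy are isomorphic}, Adv. Math. {\bf 4} (1970), 337--352.
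\bibitem{O2} D. S. Ornstein, {\it An example of a Kolmogorov automorphism that is not a Bernoulli shift}, Adv. Math. {\bf 10} (1973), 49--62.
\bibitem{OS} D. S. Ornstein and P. C. Shields, {\it An uncountable family of $K$-automorphisms}, Adv. Math. {\bf 10} (1973), 63--88.
\bibitem{SW} K. Schmidt and P. Walters, {\it Mildly mixing actions of locally compact groups}, Proc. London Math. Soc. {\bf 45} (1982), 506--518.
\bibitem{WZ} T. Ward and Q. Zhang, {\it The Abramov--Rokhlin entropy addition formula for amenable group actions}, Monatsh. Math. {\bf 114} (1992), 317--329.
\end{thebibliography}

\end{document}
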